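\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Spectrum of the links of a random geometric complex]{Spectrum of the links of a random geometric complex and local expansion in every dimension}
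\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x_1,\ldots,x_n$ be independent uniform points on the sphere $\Sph^{d-1}$, and $\tau\in(0,1)$. The $k$-dimensional random geometric complex has for faces the sets of at most $k+1$ points whose pairwise scalar products are at least $\tau$. Liu, Mohanty, Schramm and Yang proved that for $k=2$ and $d$ of order $\log n$, this model yields local spectral expanders with arbitrarily small polynomial degree. We prove that this is true in every dimension $k$. More precisely, above an explicit and sharp threshold for $\frac{\log n}{d}$, we compute the asymptotics of the second eigenvalue of all the links simultaneously.
\begin{enumerate}
\item The link of every non-empty face has two-sided expansion at most $\frac{\tau}{1+\tau}+o(1)<\frac12$. The degree of the graph can be taken smaller than $n^\eps$, with parameters which do not depend on $k$.
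\item If the scalar products are also required to be close to $\tau$, then the links of the faces with $j$ vertices have expansion close to $\frac{\tau}{1+j\tau}$. The trickling-down inequalities are then almost equalities at all the levels at once.
\end{enumerate}
The proof compares each link with an integral operator, which is asymptotically diagonalised by means of spherical harmonics and of Gaussian vectors conditioned to lie in a convex set.
\end{abstract}

\maketitle
\tableofcontents

\section{Random geometric complexes on spheres}

Throughout the paper, $\Sph^{d-1}$ is the unit sphere of $\R^d$ and $\nu$ is its uniform probability measure. We write $|\cdot|$ for Euclidean norms and cardinalities, and $\|\cdot\|$ for $L^2$ norms and operator norms. An event holds \emph{with high probability} if its probability goes to $1$ as $d\to\infty$.

\subsection{Local spectral expansion}
A simplicial complex $X$ is \emph{pure of dimension $k$} if all its maximal faces have $k+1$ vertices. Given a face $\sigma$ of such a complex, possibly empty, we denote by $W(\sigma)$ the number of ordered tuples of $k+1-|\sigma|$ vertices which complete $\sigma$ to a maximal face. If $|\sigma|\le k-1$, the \emph{link} of $\sigma$ is the weighted graph whose vertices are the $i\notin\sigma$ such that $\sigma\cup\{i\}\in X$, the pair $\{i,i'\}$ having weight $W(\sigma\cup\{i,i'\})$. Here $W$ vanishes on the sets that are not faces. The normalised adjacency matrix of the link is
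\begin{equation}\label{eq:link}
A_\sigma(i,i')=\frac{1_{i\ne i'}\,W(\sigma\cup\{i,i'\})}{\sqrt{W(\sigma\cup\{i\})\,W(\sigma\cup\{i'\})}}.
\end{equation}
It is conjugate to a stochastic matrix, and its eigenvalues are
$1=\lambda_1(\sigma)\ge\lambda_2(\sigma)\ge\cdots\ge\lambda_{\min}(\sigma)\geq -1$. We set
$$\lambda(\sigma)=\max\big(\lambda_2(\sigma),|\lambda_{\min}(\sigma)|\big).$$
A family of complexes is a family of (two-sided) \emph{local spectral expanders} if the numbers $\lambda(\sigma)$ are uniformly bounded away from $1$.

The notion goes back to Garland \cite{Gar73}. Oppenheim's \emph{trickling-down theorem} \cite{Opp18} relates the successive levels: if $\lambda_2(\sigma)\le\lambda<1$ for all the faces with $j+1$ vertices, then $\lambda_2(\sigma)\le\frac{\lambda}{1-\lambda}$ for all the faces with $j$ vertices whose link is connected. This gives a special role to the value $\frac12$. When the links of the vertices have an expansion better than $\frac12$, the expansion of the whole (connected) graph is forced by the local structure.

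Sparse complexes with this property are usually built by algebraic means. The Ramanujan complexes \cite{LSV05} and the coset complexes \cite{KO18} have bounded degree, and the Grassmannian complexes of \cite{Gol23} have subpolynomial degree. Several more elementary constructions \cite{Con19,LMY20,Gol21} stop at the value $\frac12$. As for the classical random models, they are dense. The Linial--Meshulam complexes \cite{LM06} contain a complete graph, and the $k$-dimensional clique complex of an Erd\H{o}s--R\'enyi graph requires a degree larger than $n^{1-1/k}$, see \cite{Kah14}.

\subsection{The geometric model}
We fix an integer $k\ge2$ and two real numbers $0<\tau<\tau'\le1$. Two distinct points $x,y\in\Sph^{d-1}$ are called \emph{adjacent} if
$$\tau\le\ip{x}{y}\le\tau',$$
and a \emph{clique} is a finite set of pairwise adjacent points. Let $x_1,\ldots,x_n$ be independent points with law $\nu$. The \emph{random geometric complex} $X^k(n,d,\tau,\tau')$ has for faces the sets $\sigma\subset\{1,\ldots,n\}$ with $|\sigma|\le k+1$ such that $\{x_i,\ i\in\sigma\}$ is a clique. We identify a face with the corresponding clique. The main case is $\tau'=1$, which gives the $k$-skeleton of the clique complex of the usual random geometric graph.

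Liu, Mohanty, Schramm and Yang \cite{LMSY23} proved that for any $\eps>0$, one can choose $\tau$ and $d=\Theta(\log n)$ so that $X^2(n,d,\tau,1)$ has average degree $n^\eps$, and vertex links whose second eigenvalue is bounded by a constant smaller than $\frac12$. This was the first natural random model with these properties. Their theorem is restricted to $k=2$, and to our knowledge the case $k\ge3$ has remained open.

Three difficulties appear in higher dimension. The link of a face lives on an intersection of spherical caps, whose shape depends on the face and may be degenerate. The weights of its edges vary by factors that are exponential in $d$. Finally, one cannot treat only the smallest links and then apply the trickling-down theorem, because this would require the bound $\frac1k$ for all of them, including the atypical ones; see Example \ref{ex:edge}.

\subsection{Main results and outline of the paper}
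We associate to a clique $\sigma$ the closed convex set
$$C_\sigma=\{u\in\R^d\ |\ \forall x\in\sigma,\ \ip{u}{x}\ge\tau\}.$$
Its point $u_\sigma$ with minimal norm is called the \emph{centre} of $\sigma$, and we set
$$s_\sigma=|u_\sigma|^2,\qquad \gamma_\sigma=\frac{\tau-s_\sigma}{1-s_\sigma}.$$
Thus $\gamma_\emptyset=\tau$, and we shall see in Lemma \ref{lem:centre} that
\begin{equation}\label{eq:gammabounds}
\frac{\tau}{1+j\tau}\le\gamma_\sigma\le\frac{\tau}{1+\tau}\qquad\text{if }|\sigma|=j\ge1.
\end{equation}
We also introduce the increasing sequence
$$I_k=\frac12\log\frac{1+(k-1)\tau}{(1-\tau)(1+k\tau)},\qquad I_k<I_\infty=\frac12\log\frac1{1-\tau}.$$

\begin{theorem}\label{thm:main}
Fix $k\ge2$, $0<\tau<\tau'\le1$, $\beta>I_k$ and $\eta>0$. Suppose that $d\to\infty$ and that $n\ge\e^{\beta d}$. With high probability, $X^k(n,d,\tau,\tau')$ is pure of dimension $k$, and all its faces $\sigma$ with $0\le|\sigma|\le k-1$ satisfy
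$$|\lambda_2(\sigma)-\gamma_\sigma|\le\eta\qquad\text{and}\qquad\lambda_{\min}(\sigma)\ge-\eta.$$
\end{theorem}

\begin{example}\label{ex:edge}
If $\sigma=\{x,y\}$ with $\ip{x}{y}=t$, then $u_\sigma=\frac{\tau}{1+t}(x+y)$ and
$$\gamma_\sigma=\frac{\tau\,(1+t-2\tau)}{1+t-2\tau^2}.$$
This equals $\frac{\tau}{1+2\tau}$ for an edge with maximal length, and it tends to $\frac{\tau}{1+\tau}$ as $t\to1$. Hence, if $\tau$ is close to $1$, the link of a very short edge has a second eigenvalue close to $\frac12$ instead of $\frac13$.
\end{example}

The first consequence is the extension of the theorem of \cite{LMSY23} to every dimension. The same random graph works for all the values of $k$.

\begin{corollary}\label{cor:ball}
Let $\eps>0$. Choose $\tau\in(0,1)$ such that $\log(1+\tau)<\eps\log\frac1{1-\tau}$, and set $d=\lfloor(\log n)/I_\infty\rfloor$. For any fixed $k\ge2$ and $\eta>0$, with high probability as $n\to\infty$, the complex $X^k(n,d,\tau,1)$ is pure of dimension $k$, each vertex has at most $n^\eps$ neighbours, $\lambda(\emptyset)\le\tau+\eta$, and
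$$\lambda(\sigma)\le\frac{\tau}{1+\tau}+\eta\qquad\text{for every face $\sigma$ with }1\le|\sigma|\le k-1.$$
\end{corollary}

If the short edges are discarded, then the expansion improves with the size of the face.

\begin{corollary}\label{cor:annulus}
With the notations of Corollary \ref{cor:ball}, suppose that $\tau'>\tau$ is fixed and close enough to $\tau$. With high probability, $X^k(n,d,\tau,\tau')$ is pure of dimension $k$, each vertex has at most $n^\eps$ neighbours, and
$$\left|\lambda(\sigma)-\frac{\tau}{1+|\sigma|\,\tau}\right|\le\eta\qquad\text{for every face $\sigma$ with }0\le|\sigma|\le k-1.$$
The same estimate holds for $\lambda_2(\sigma)$.
\end{corollary}

For $\eta$ small, the smallest links of these complexes have an expansion strictly better than $\frac1k$. Moreover, the map $\lambda\mapsto\frac{\lambda}{1-\lambda}$ sends $\frac{\tau}{1+(j+1)\tau}$ to $\frac{\tau}{1+j\tau}$, so each step of the trickling-down theorem is almost an equality. Our last result shows that the threshold $I_k$ cannot be lowered.

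\begin{proposition}\label{prop:threshold}
If $I_{k-1}<\beta<I_k$ and $n=\lceil\e^{\beta d}\rceil$, then with high probability a proportion $1-o(1)$ of the faces with $k$ vertices of $X^k(n,d,\tau,\tau')$ are maximal.
\end{proposition}

\begin{remark}
These complexes are not as sparse as the algebraic ones. Their degree is polynomial, and the spectral gap $1-\tau$ goes to $0$ with $\eps$. We do not address the problem of finding geometric models with bounded or polylogarithmic degree.
\end{remark}

\noindent\textbf{Continuous links.}
In fixed dimension, the large eigenvalues of a random geometric graph on a symmetric space are computed by passing to an integral operator \cite{KG00} and by diagonalising it with the zonal spherical functions; see \cite[Section 3.4]{Mel19}. A link is not homogeneous, but it is invariant by the rotations that fix the face. As in \cite{LMSY23} for a single cap, we therefore separate an angular variable from a low-dimensional one. The zonal functions deal with the first variable. For the second one, we prove two estimates which are uniform in the shape of the face. The operator is localised near the centre $u_\sigma$, and in this region it is close to the operator of a Gaussian vector conditioned to lie in $C_\sigma$. Section \ref{sec:ingredients} gathers the tools, and Section \ref{sec:continuous} performs the computation.

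\medskip
\noindent\textbf{From the continuous links to the random complex.}
In Section \ref{sec:discrete}, we prove a quantitative law of large numbers for the spectrum of a kernel matrix. Its probability of failure is small enough to allow a union bound over all the faces.

\medskip
In the sequel, $c$ and $C$ are positive constants which depend only on $k$, $\tau$ and $\tau'$, and which may change from line to line. We write $d^{O(1)}$ for a factor between $d^{-C}$ and $d^{C}$, and we assume $d$ to be large. \emph{All the estimates $o(1)$ are uniform with respect to the cliques.} The lemmas hold for any $k\ge1$.

\section{Ingredients from convexity and harmonic analysis}\label{sec:ingredients}

\subsection{The centre of a clique}
We set $\kappa=\frac{k\tau}{1+(k-1)\tau}<1$.

\begin{lemma}\label{lem:centre}
Let $\sigma$ be a clique with $j\le k$ points.
\begin{enumerate}
\item We have $u_\sigma=\sum_{x\in\sigma}\alpha_xx$, with $\alpha_x\ge0$, and with $\alpha_x=0$ unless $\ip{u_\sigma}{x}=\tau$. Moreover, $\sum_{x}\alpha_x=s_\sigma/\tau\le\kappa$.
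\item If $j\ge1$, then $\frac{j\tau^2}{1+(j-1)\tau'}\le s_\sigma\le\frac{j\tau^2}{1+(j-1)\tau}$. In particular, \eqref{eq:gammabounds} holds.
\item For any $x\in\sigma$, $\ip{u_\sigma}{x}\le\max(\tau,\kappa\tau')<\tau'$.
\item For any $u\in C_\sigma$, we have $\ip{u_\sigma}{u-u_\sigma}=\sum_x\alpha_x(\ip{x}{u}-\tau)\ge0$ and
\begin{equation}\label{eq:excess}
|u|^2-s_\sigma=|u-u_\sigma|^2+2\ip{u_\sigma}{u-u_\sigma}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. If $j\ge1$, then $C_\sigma$ contains $\sigma$ and does not contain $0$. The decomposition in (1) is given by the Karush--Kuhn--Tucker conditions, and its scalar product with $u_\sigma$ yields $s_\sigma=\tau\sum_x\alpha_x$. Therefore,
$$s_\sigma\ge(1-\tau)\sum_x\alpha_x^2+\tau\Big(\sum_x\alpha_x\Big)^2\ge\frac{1+(j-1)\tau}{j}\,\frac{s_\sigma^2}{\tau^2}.$$
This proves the upper bound in (2), as well as the inequality $s_\sigma\le\kappa\tau$. The lower bound follows from
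$$j\tau\le\Big\langle u_\sigma,\sum_{x\in\sigma}x\Big\rangle\le\sqrt{s_\sigma}\,\sqrt{j(1+(j-1)\tau')}.$$
In particular $s_\sigma\ge\tau^2$, and we get \eqref{eq:gammabounds} because $s\mapsto\frac{\tau-s}{1-s}$ is decreasing. For (3), either $\ip{u_\sigma}{x}=\tau$, or $\alpha_x=0$ and $\ip{u_\sigma}{x}\le\tau'\sum_{x'}\alpha_{x'}$. Finally, (4) is a direct consequence of (1).
\end{proof}

We denote by $E_\sigma$ the linear span of $\sigma$, and by $\Pi_\sigma$ the orthogonal projection onto $E_\sigma$. If $y\in C_\sigma$, then $\Pi_\sigma y\in C_\sigma$, and we call \emph{excess} of $y$ the quantity
$$e_\sigma(y)=|\Pi_\sigma y|^2-s_\sigma\ \ge\ |\Pi_\sigma y-u_\sigma|^2.$$

\subsection{Zonal functions in large dimension}
Let $D\ge3$. We write $f=\sum_{\ell\ge0}f_\ell$ for the expansion in spherical harmonics of a real function $f\in L^2(\Sph^{D-1})$. If $(\theta,\theta')$ is a uniform pair of points of $\Sph^{D-1}$ with scalar product $t$, then the Funk--Hecke formula reads
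\begin{equation}\label{eq:funk}
\E[f(\theta)f'(\theta')]=\sum_{\ell\ge0}Z_\ell(t)\,\ip{f_\ell}{f'_\ell},
\end{equation}
where $Z_\ell$ is the zonal function of degree $\ell$, normalised by $Z_\ell(1)=1$. By Laplace's formula, $Z_\ell(t)=\E[z^\ell]$, where $z=t+\mathrm{i}\sqrt{1-t^2}\,\xi$ and $\xi$ is a coordinate of a uniform point of $\Sph^{D-2}$. Both formulas can be found in \cite[Chapter 2]{AH12}.

\begin{lemma}\label{lem:zonal}
For any $\gamma\in[0,1)$, $t\in[-1,1]$ and $\ell\ge0$,
$$|Z_\ell(t)-\gamma^\ell|\le\frac{|t-\gamma|+(D-1)^{-1/2}}{1-\gamma}.$$
\end{lemma}

\begin{proof}
Since $|z|\le1$, we have $|z^\ell-\gamma^\ell|\le|z-\gamma|\sum_{i\ge0}\gamma^i$. Moreover, $|z-\gamma|\le|t-\gamma|+|\xi|$ and $\E[\xi^2]=\frac1{D-1}$.
\end{proof}

\subsection{Gaussian vectors conditioned on a convex set}
The next lemma says that a convex constraint does not increase the maximal correlation of exchangeable Gaussian vectors. The bound does not depend on the convex set, and this is what allows us to deal with degenerate faces.

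\begin{lemma}\label{lem:gauss}
Let $E$ be a Euclidean space, $K\subset E$ be a closed convex set with non-empty interior, and $m\ge2$. Let $\zeta,\xi_1,\ldots,\xi_m$ be independent centred Gaussian vectors of $E$, with covariance $a\,\mathrm{Id}$ for $\zeta$ and $b\,\mathrm{Id}$ for the $\xi_p$'s, where $a,b>0$. Set $u_p=\zeta+\xi_p$ and $\gamma=\frac a{a+b}$, and denote by $\widetilde\E$ the expectation conditionally on $\{u_1,\ldots,u_m\in K\}$. Then, for any square-integrable function $F$,
$$0\le\widetilde\E[F(u_1)F(u_2)]\le\gamma\,\widetilde\E[F(u_1)^2]+(1-\gamma)\,\big(\widetilde\E[F(u_1)]\big)^2.$$
\end{lemma}

\begin{proof}
After the conditioning, the $u_p$'s are still independent and identically distributed given $\zeta$. Set $PF(\zeta)=\widetilde\E[F(u_1)\,|\,\zeta]$, and let $P^*$ be the adjoint operator, which is the conditional expectation given $u_1$. Then $\widetilde\E[F(u_1)F(u_2)]=\ip{F}{P^*PF}\ge0$.

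We use the Brascamp--Lieb inequality \cite{BL76}: if a probability measure $\mu$ has for density the product of $\e^{-|x|^2/2v}$ by a log-concave function, then $\mathrm{Var}_\mu(F)\le v\Lip(F)^2$. The tilted probability measures $\mu_w\propto\e^{\ip{w}{x}/b}\mu$ satisfy the same hypothesis. The gradient of $w\mapsto\mu_w(F)$ is $\frac1b\,\mathrm{Cov}_{\mu_w}(F,x)$, so its norm is at most $\frac vb\Lip(F)$ by the Cauchy--Schwarz inequality.

The law of $u_1$ given $\zeta=w$ is of this form with $v=b$, hence $\Lip(PF)\le\Lip(F)$. The law of $\zeta$ given $u_1=w$ has a density proportional to
$$\exp\left(-\frac{|x|^2}{2a}-\frac{|x-w|^2}{2b}\right)\,\Prob[x+\xi_2\in K]^{\,m-1}.$$
The last factor is log-concave by Pr\'ekopa's theorem. So this law is of the same form with $v=\frac{ab}{a+b}$, and $\Lip(P^*PF)\le\gamma\Lip(F)$.

We conclude by a standard argument, see for instance \cite{Oll09}. If $F$ is Lipschitz with mean zero, then $\|(P^*P)^rF\|=O(\gamma^r)$ as $r\to\infty$, so the spectral measure of $F$ is supported by $[0,\gamma]$. Such functions are dense in the orthogonal complement of the constants, which ends the proof.
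\end{proof}

\section{Asymptotics of the spectrum of a continuous link}\label{sec:continuous}

In this section, $\sigma$ is a deterministic clique with $j\le k$ points, and $m=k+1-j$. Let $\Omega_\sigma$ be the set of the tuples $(y_1,\ldots,y_m)\in(\Sph^{d-1})^m$ which complete $\sigma$ to a clique with $k+1$ points, and
$$V(\sigma)=\nu^{\otimes m}(\Omega_\sigma).$$
This volume is positive by Lemma \ref{lem:laplace} below. We denote by $\Prob$ and $\E$ the uniform probability on $\Omega_\sigma$ and its expectation, and by $\pi_\sigma$ the law of $y_1$. If $m\ge2$, then the law of $y_2$ given $y_1=y$ is $\pi_{\sigma\cup\{y\}}$. In this case, the \emph{continuous link} of $\sigma$ is the self-adjoint Markov operator
$$T_\sigma f(y)=\E[f(y_2)\,|\,y_1=y],\qquad f\in L^2(\pi_\sigma).$$

\begin{theorem}\label{thm:continuous}
If $|\sigma|\le k-1$, then the spectrum of $T_\sigma$ on the orthogonal complement of the constants is included in $[-o(1),\gamma_\sigma+o(1)]$, and its maximum is $\gamma_\sigma+o(1)$.
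\end{theorem}

\subsection{Gaussian approximation of the Gram matrix}
We drop the index $\sigma$ from $E_\sigma$, $s_\sigma$ and $\gamma_\sigma$. Write
$$y_p=u_p+r_p\theta_p,\qquad u_p=\Pi_\sigma y_p,\qquad r_p=\sqrt{1-|u_p|^2},$$
where $\theta_p$ belongs to the unit sphere of $E^\perp$, and set $D=\dim E^\perp$. Let $G=(g_{pq})$ be the Gram matrix of the $y_p$'s, and $U=(\ip{u_p}{u_q})$ be the Gram matrix of the $u_p$'s. If $\sigma=\emptyset$, then $E=\{0\}$, and its Lebesgue measure is a unit mass.

Under $\nu^{\otimes m}$, the variables $((u_p)_p,(g_{pq})_{p<q})$ have the density
\begin{equation}\label{eq:density}
L_d\,\det(G-U)^N\,1_{G-U>0},\qquad N=\frac{D-m-1}2,\qquad L_d=d^{O(1)}.
\end{equation}
Indeed, $u_p$ has a density proportional to $r_p^{D-2}$. The Gram matrix $\Theta$ of the $\theta_p$'s is independent of the $u_p$'s, and it has a density proportional to $(\det\Theta)^N$; this is the null law of a sample correlation matrix \cite[Chapter 5]{Mui82}. Now $(G-U)_{pq}=r_pr_q\Theta_{pq}$, and the Jacobian of the map $\Theta\mapsto G$ is $\prod_pr_p^{m-1}$, so the powers of $r_p$ cancel. The estimate on $L_d$ holds because $\det(G-U)^N$ is at most $1$ on a bounded domain, and is bounded from below on a ball of radius $c/d$ around $(u,G)=(0,\mathrm{Id})$.

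Let $J$ be the $m\times m$ matrix with all its entries equal to $1$. We set
$$a=\tau-s\ge(1-\kappa)\tau,\qquad b=1-\tau,\qquad R=b\,\mathrm{Id}+aJ,\qquad\Delta=G-U-R.$$
Note that $\frac a{a+b}=\gamma$. On the domain $\mathcal D=(C_\sigma\cap E)^m\times[\tau,+\infty)^{\binom m2}$, we consider the three functions
\begin{align*}
\Exc&=\sum_pe_\sigma(u_p)+\sum_{p<q}(g_{pq}-\tau),\\
\varphi&=\left(\frac{\det(G-U)}{\det R}\right)^{N}1_{G-U>0}\ \prod_{p<q}1_{g_{pq}\le\tau'}\prod_{p}\prod_{x\in\sigma}1_{\ip{u_p}{x}\le\tau'},\\
\widetilde\varphi&=\exp\big(N\tr(R^{-1}\Delta)\big).
\end{align*}
The law of $(u,G)$ under $\Prob$ has a density proportional to $\varphi$. Let $\widetilde\Prob$ be the probability measure on $\mathcal D$ with a density proportional to $\widetilde\varphi$. Under $\widetilde\Prob$, the density of $(u_1,\ldots,u_m)$ is proportional to $\exp(-N\tr(R^{-1}U))$ on $(C_\sigma\cap E)^m$. This is exactly the law of Lemma \ref{lem:gauss}, with $K=C_\sigma\cap E$ and with the variances $\frac a{2N}$ and $\frac b{2N}$.

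\begin{lemma}\label{lem:pointwise}
On $\mathcal D$, we have $\varphi\le\widetilde\varphi$ and $\e^{-Cd\,\Exc}\le\widetilde\varphi\le\e^{-cd\,\Exc}$. On the set $\{\Exc\le d^{-2/3}\}$, we have $\varphi=(1-o(1))\,\widetilde\varphi$.
\end{lemma}

\begin{proof}
The first inequality is the concavity of $\log\det$. Write $e_p=e_\sigma(u_p)$. We have
$$2\,(\ip{u_p}{u_q}-s)=e_p+e_q-|u_p-u_q|^2\qquad\text{and}\qquad|u_p-u_q|^2\le2e_p+2e_q,$$
so all the entries of $\Delta$ are bounded by $\Exc$ in absolute value. Since $R\ge b\,\mathrm{Id}$, this gives the lower bound on $\widetilde\varphi$.

Next, $R^{-1}=\frac1b(\mathrm{Id}-\vartheta J)$ with $\vartheta=\frac a{b+ma}\ge c$. As $|\sum_pu_p|^2\le m\sum_p|u_p|^2$, we obtain
\begin{align*}
-\tr(R^{-1}\Delta)&=\frac{2\vartheta}b\sum_{p<q}(g_{pq}-\tau)+\frac1b\left(\sum_p|u_p|^2-\vartheta\,\Big|\sum_pu_p\Big|^2\right)-\frac{ms}{b+ma}\\
&\ge\frac{2\vartheta}b\sum_{p<q}(g_{pq}-\tau)+\frac1{b+ma}\sum_pe_p\ \ge\ c\,\Exc.
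\end{align*}

Suppose finally that $\Exc\le d^{-2/3}$. Then $G-U=R+\Delta$ is positive definite, $g_{pq}\le\tau+d^{-2/3}$ and $|u_p-u_\sigma|\le d^{-1/3}$. By Lemma \ref{lem:centre}(3), all the indicator functions in $\varphi$ are equal to $1$. A Taylor expansion yields $\log(\varphi/\widetilde\varphi)=O(d\,\Exc^2)=O(d^{-1/3})$.
\end{proof}

We now integrate these estimates. The important region is
$$\mathcal A=\{u\in C_\sigma\cap E\ |\ e_\sigma(u)\le d^{-3/4}\}.$$
We denote by $\Phi$ and $\widetilde\Phi$ the normalised densities of $\Prob$ and $\widetilde\Prob$ on $\mathcal D$, and by $\int_{u_1=u}$ an integral over all the variables but $u_1$, which is fixed equal to $u$.

\begin{lemma}\label{lem:laplace}
For any clique $\sigma$ with at most $k$ points:
\begin{enumerate}
\item $V(\sigma)=(\det R)^{d/2}\,d^{O(1)}$;
\item $\pi_\sigma(\{y\ |\ e_\sigma(y)>d^{-4/5}\})=o(1)$;
\item if $m\ge2$, then uniformly in $u\in\mathcal A$,
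$$\Prob[\Exc>d^{-2/3}\,|\,u_1=u]=o(1)\qquad\text{and}\qquad\int_{u_1=u}|\Phi-\widetilde\Phi|=o(1)\int_{u_1=u}\Phi.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The integral of $\e^{-\Exc}$ over $\mathcal D$ is bounded by a constant, and the same is true when $u_1$ is fixed. So, by Lemma \ref{lem:pointwise}, for any $t\ge0$,
\begin{equation}\label{eq:tail}
\int\widetilde\varphi\,1_{\Exc\ge t}\le C\e^{-cdt}\qquad\text{and}\qquad\int_{u_1=u}\widetilde\varphi\,1_{\Exc\ge t}\le C\e^{-cdt}.
\end{equation}
On the other hand, the ball of $E$ with centre $(1+\frac1d)u_\sigma$ and radius $\frac\tau d$ is included in $C_\sigma$. If the $u_p$'s belong to this ball and the $g_{pq}$'s belong to $[\tau,\tau+\frac1d]$, then $\Exc\le C/d$. Hence $\int\varphi\ge d^{-C}$. Together with \eqref{eq:density} and \eqref{eq:tail}, this proves (1) and (2). It also shows that $\int\varphi=(1-o(1))\int\widetilde\varphi$.

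If $u_1=u\in\mathcal A$ is fixed, the same choice of the other variables gives $\Exc\le2d^{-3/4}$, so
$$\int_{u_1=u}\varphi\ge d^{-C}\e^{-Cd^{1/4}}.$$
By \eqref{eq:tail}, the contribution of $\{\Exc>d^{-2/3}\}$ to the integral of $\widetilde\varphi$, and therefore to that of $\varphi$, is at most $C\e^{-cd^{1/3}}$. This is negligible in comparison. Outside this set, $\varphi=(1-o(1))\widetilde\varphi$, whence (3).
\end{proof}

\subsection{Localisation near the centre}
An eigenfunction of $T_\sigma$ could \emph{a priori} be supported by atypical points, for which the Gaussian approximation is not valid. The following deterministic lemma rules this out: if each of two points is typical given the other one, then both are typical.

\begin{lemma}\label{lem:contraction}
Let $\sigma\cup\{y,z\}$ be a clique with $|\sigma|+2\le k+1$ points. If $e_{\sigma\cup\{y\}}(z)\le\delta$ and $e_{\sigma\cup\{z\}}(y)\le\delta$, then $e_\sigma(y)\le C\delta$ and $e_\sigma(z)\le C\delta$.
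\end{lemma}

\begin{proof}
Set $w=\Pi_\sigma y-u_\sigma$, $w'=\Pi_\sigma z-u_\sigma$ and $\rho=\sigma\cup\{y\}$. By Lemma \ref{lem:centre}(1),
$$u_\rho=v+\mu y,\qquad v=\sum_{x\in\sigma}\alpha_xx\in E_\sigma,\qquad\alpha_x\ge0,\qquad0\le\mu\le\kappa.$$
Lemma \ref{lem:centre}(4), applied to the clique $\rho$ and to the vector $\Pi_\rho z$, gives
$$|\Pi_\rho z-u_\rho|\le\sqrt\delta\qquad\text{and}\qquad\sum_{x\in\sigma}\alpha_x(\ip{x}{z}-\tau)\le\frac\delta2.$$
Since $\ip{x}{u_\sigma}\ge\tau$ for $x\in\sigma$, the second inequality implies $\ip{v}{w'}\le\frac\delta2$. The projection onto $E_\sigma$ of the first one yields
$$|(1-\mu)u_\sigma+w'-\mu w-v|\le\sqrt\delta.$$
Taking the scalar product with $w'$, and using $\ip{u_\sigma}{w'}\ge0$, we get
\begin{equation}\label{eq:contraction}
(1-\kappa)\ip{u_\sigma}{w'}+|w'|^2\le\kappa\,|w|\,|w'|+\frac\delta2+\sqrt\delta\,|w'|.
\end{equation}
By symmetry, the same inequality holds with $w$ and $w'$ exchanged. Therefore, $M=\max(|w|,|w'|)$ satisfies $(1-\kappa)M^2\le\frac\delta2+\sqrt\delta M$, so $M^2\le C\delta$. Going back to \eqref{eq:contraction}, we see that $\ip{u_\sigma}{w'}$ and $\ip{u_\sigma}{w}$ are at most $C\delta$, and we conclude by \eqref{eq:excess}.
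\end{proof}

\begin{corollary}\label{cor:localisation}
Suppose that $m\ge2$. For $f\in L^2(\pi_\sigma)$, set $f_{\mathcal A}(y)=f(y)\,1_{\Pi_\sigma y\in\mathcal A}$. Then
$$\ip{f}{T_\sigma f}=\ip{f_{\mathcal A}}{T_\sigma f_{\mathcal A}}+o(1)\,\|f\|^2.$$
\end{corollary}

\begin{proof}
Let $B_{12}$ be the event $\{e_{\sigma\cup\{y_1\}}(y_2)>d^{-4/5}\}$, and let $B_{21}$ be the symmetric event. By Lemma \ref{lem:contraction}, outside $B_{12}\cup B_{21}$, both $u_1$ and $u_2$ belong to $\mathcal A$. By Lemma \ref{lem:laplace}(2) for the clique $\sigma\cup\{y_1\}$, we have $\Prob[B_{12}\,|\,y_1]=o(1)$, uniformly in $y_1$. The difference between the two quadratic forms is therefore at most
$$2\,\E\big[|f(y_1)f(y_2)|\,1_{B_{12}}\big]\le2\,\big(\E[f(y_1)^2\,1_{B_{12}}]\big)^{1/2}\,\|f\|=o(1)\,\|f\|^2.\qedhere$$
\end{proof}

\subsection{Computation of the spectral gap}

\begin{proof}[Proof of Theorem \ref{thm:continuous}]
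Consider first a real function $f$ such that $f=f_{\mathcal A}$. We view it as a function of $(u,\theta)$, and we denote by $f_\ell(u)$ the components of $f(u,\cdot)$ in spherical harmonics. We set $F(u)^2=\sum_\ell\|f_\ell(u)\|^2$. Thus, $F$ vanishes outside $\mathcal A$, and $\E[F(u_1)^2]=\|f\|^2$.

The measure $\Prob$ is invariant by the orthogonal group of $E^\perp$. Hence, given $(u,G)$, the pair $(\theta_1,\theta_2)$ is uniform among the pairs with scalar product
$$t=\frac{a+\Delta_{12}}{\sqrt{(a+b+\Delta_{11})(a+b+\Delta_{22})}}.$$
By \eqref{eq:funk},
$$\ip{f}{T_\sigma f}=\E\Big[\sum_{\ell\ge0}Z_\ell(t)\,\ip{f_\ell(u_1)}{f_\ell(u_2)}\Big].$$
We make two replacements in this formula.
\begin{itemize}
\item Set $\omega(t)=\sup_\ell|Z_\ell(t)-\gamma^\ell|\le2$. If $\Exc\le d^{-2/3}$, then $t=\gamma+o(1)$. Lemmas \ref{lem:zonal} and \ref{lem:laplace}(3) give $\E[\omega(t)\,|\,u_1=u]=o(1)$, uniformly on $\mathcal A$. By symmetry between the indices $1$ and $2$, the replacement of $Z_\ell(t)$ by $\gamma^\ell$ creates an error of at most
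$$\E[\omega(t)F(u_1)F(u_2)]\le\E[\omega(t)F(u_1)^2]=o(1)\,\|f\|^2.$$
\item By the second estimate of Lemma \ref{lem:laplace}(3), the replacement of $\E$ by $\widetilde\E$ then creates an error of at most
$$\int|\Phi-\widetilde\Phi|\,F(u_1)F(u_2)\le\int|\Phi-\widetilde\Phi|\,F(u_1)^2=o(1)\,\|f\|^2.$$
\end{itemize}
We have thus shown that
\begin{equation}\label{eq:diagonal}
\ip{f}{T_\sigma f}=\sum_{\ell\ge0}\gamma^\ell\,\widetilde\E\big[\ip{f_\ell(u_1)}{f_\ell(u_2)}\big]+o(1)\,\|f\|^2.
\end{equation}
Lemma \ref{lem:gauss}, applied to each coordinate of $f_\ell$, shows that all the terms of this series are non-negative. The term of index $\ell\ge1$ is at most $\gamma\,\widetilde\E[\|f_\ell(u_1)\|^2]$ by the Cauchy--Schwarz inequality. The term of index $0$ is at most $\gamma\,\widetilde\E[f_0(u_1)^2]+(\widetilde\E[f_0(u_1)])^2$ by Lemma \ref{lem:gauss}. Using Lemma \ref{lem:laplace}(3) in order to return to $\Prob$, we obtain
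\begin{equation}\label{eq:form}
-o(1)\,\|f\|^2\le\ip{f}{T_\sigma f}\le(\gamma+o(1))\,\|f\|^2+\pi_\sigma(f)^2.
\end{equation}

Let now $f$ be an arbitrary function with $\pi_\sigma(f)=0$. By Lemma \ref{lem:laplace}(2), $\pi_\sigma(f_{\mathcal A})=o(1)\|f\|$. So Corollary \ref{cor:localisation} and \eqref{eq:form} show that $\ip{f}{T_\sigma f}$ lies between $-o(1)\|f\|^2$ and $(\gamma+o(1))\|f\|^2$.

Finally, let $f(u,\theta)=1_{u\in\mathcal A}\,\psi(\theta)$, where $\psi$ is a linear form with norm $1$ in $L^2(\Sph^{D-1})$. This function has mean zero and norm $1-o(1)$. By Lemma \ref{lem:laplace}, $\widetilde\Prob[u_1\in\mathcal A]=1-o(1)$, so \eqref{eq:diagonal} gives $\ip{f}{T_\sigma f}=\gamma+o(1)$.
\end{proof}

\section{From the continuous links to the random complex}\label{sec:discrete}

\subsection{A quantitative law of large numbers for kernel matrices}
We need a version of the theorem of Koltchinskii and Gin\'e \cite{KG00} in which the kernel depends on $n$. For unweighted graphs, a result of this kind is obtained in \cite{LMSY23} by the trace method. Our kernels have very unequal weights, and we rely instead on the following matrix Chernoff inequalities. Let $Y$ be a finite sum of independent positive semi-definite matrices with norm at most $L$.
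\begin{itemize}
\item If $\E[Y]$ is the identity matrix of size $r$ and $0<\eta<1$, then by \cite[Theorem 5.1.1]{Tro15},
\begin{equation}\label{eq:mc1}
\Prob[\|Y-\mathrm{Id}\|>\eta]\le2r\,\e^{-\eta^2/3L}.
\end{equation}
\item If $\mu\ge\max(\|\E[Y]\|,L)$, then
\begin{equation}\label{eq:mc2}
\Prob[\|Y\|>2\mu]\le2\left(1+\frac{\tr\E[Y]}\mu\right)\e^{-\mu/3L}.
\end{equation}
This is \cite[Theorem 7.2.1]{Tro15}, applied to $Y\oplus0$ with the upper bound $\E[Y]\oplus\mu$ for its expectation. The dimension does not appear in \eqref{eq:mc2}. By compression to finite-dimensional subspaces, the inequality therefore holds for trace class operators on a separable Hilbert space.
\end{itemize}

\begin{proposition}\label{prop:sampling}
Let $h$ be a real symmetric measurable kernel on a standard probability space $(S,\nu)$, and $H$ be the corresponding operator on $L^2(\nu)$. Suppose that $\|H\|\le1$, and that for some $B\ge1$,
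$$\sup_{y,z}|h(y,z)|\le B,\qquad\sup_y\int h(y,z)^2\,\nu(dz)\le B.$$
Let $\eta\in(0,1)$ and $n\ge B/\eta^3$. Let $\Lambda$ be the diagonal matrix formed by the eigenvalues of $H$ with modulus larger than $\eta$. Given independent points $x_1,\ldots,x_n$ with law $\nu$, set $H_n=\frac1n(1_{i\ne j}\,h(x_i,x_j))_{i,j}$. With probability at least $1-80\,n^2\exp(-\frac{\eta^4n}{12B})$, there exists a matrix $O$ with orthonormal columns such that
$$\|H_n-O\Lambda O^t\|\le13\eta.$$
\end{proposition}

\begin{proof}
We set $q=\exp(-\frac{\eta^4n}{12B})$, and we treat separately the large and the small eigenvalues.

\medskip
\noindent\emph{Large eigenvalues.} Let $\lambda_1,\ldots,\lambda_r$ be the entries of $\Lambda$. The squared Hilbert--Schmidt norm of $H$ is at most $B$, so $r\le B/\eta^2\le n$. We choose orthonormal eigenfunctions $\psi_1,\ldots,\psi_r$, defined everywhere by $\lambda_l\psi_l(y)=\ip{h(y,\cdot)}{\psi_l}$. By Bessel's inequality,
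\begin{equation}\label{eq:bessel}
\sum_{l=1}^r\psi_l(y)^2\le\frac B{\eta^2}\qquad\text{for every }y.
\end{equation}
Let $\Psi=(\psi_l(x_i)/\sqrt n)_{i,l}$. By \eqref{eq:mc1} with $L=\frac B{\eta^2n}$, we have $\|\Psi^t\Psi-\mathrm{Id}\|\le\eta$ outside an event with probability at most $2nq$. The polar decomposition $\Psi=OQ$ then satisfies $\|Q-\mathrm{Id}\|\le\eta$, so
$$\|\Psi\Lambda\Psi^t-O\Lambda O^t\|\le3\eta.$$
By \eqref{eq:bessel}, the diagonal entries of $\Psi\Lambda\Psi^t$ are at most $\frac B{\eta^2n}\le\eta$ in absolute value.

\medskip
\noindent\emph{Small eigenvalues.} Set $h'(y,z)=h(y,z)-\sum_l\lambda_l\psi_l(y)\psi_l(z)$, and let $H'$ and $H'_n$ be the corresponding operator and matrix. It remains to prove that $\|H'_n\|\le9\eta$ with the required probability. The function $h'(y,\cdot)$ is an orthogonal projection of $h(y,\cdot)$, so
$$\|H'\|\le\eta,\qquad\sup_y\|h'(y,\cdot)\|^2\le B,\qquad\sup|h'|\le\frac{2B}{\eta^2}.$$

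Fix $I\subset\{1,\ldots,n\}$, and let $M_I$ be the matrix with columns $v_j=(h'(x_i,x_j))_{i\in I}$, $j\notin I$. We discard three events.
\begin{enumerate}
\item The operator $Y=\sum_{i\in I}h'(x_i,\cdot)\otimes h'(x_i,\cdot)$ has expectation $|I|\,(H')^2$. By \eqref{eq:mc2} with $L=B$ and $\mu=\eta^2n$, we have $\|Y\|\le2\eta^2n$ outside an event with probability at most $4nq$.
\item Given $x_j$, the number $|v_j|^2$ is a sum of independent variables in $[0,4B^2/\eta^4]$, with total mean at most $Bn$. By the scalar Chernoff inequality, $|v_j|^2\le2Bn$ for all $j\notin I$, outside an event with probability at most $nq$.
\item Condition on $(x_i)_{i\in I}$, with $\|Y\|\le2\eta^2n$. The $v_j$'s are then independent, and $\E[v_jv_j^t]$ is the Gram matrix of the functions $h'(x_i,\cdot)$, whose norm is $\|Y\|$. We apply \eqref{eq:mc2} to $\sum_{j\notin I}v_jv_j^t\,1_{|v_j|^2\le2Bn}$, with $L=2Bn$ and $\mu=2\eta^2n^2$. This sum has norm at most $4\eta^2n^2$ outside an event with probability at most $4nq$.
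\end{enumerate}
Consequently, $\Prob[\|M_I\|>2\eta n]\le9nq$. In any case, $\|M_I\|\le2Bn/\eta^2$.

We conclude by decoupling, as in \cite{BT87}. The matrix $H'_n$ has a zero diagonal, so it is the average over all the subsets $I$ of the matrices $\frac4nM_I$, completed by zeroes. Hence,
$$\E\big[(\|H'_n\|-8\eta)_+\big]\le\frac{8B}{\eta^2}\cdot9nq.$$
By Markov's inequality, $\Prob[\|H'_n\|>9\eta]\le72\,n^2q$.
\end{proof}

\subsection{Counting the faces}
We extend the definition of $V$ by setting $V(\sigma)=1$ for a clique with $k+1$ points. We write $\sigma y$ for $\sigma\cup\{y\}$, with the convention that $V(\sigma y)=0$ unless $\sigma y$ is a clique with $|\sigma|+1$ points. If $|\sigma|\le k$, the density of $\pi_\sigma$ with respect to $\nu$ is
$$w_\sigma(y)=\frac{V(\sigma y)}{V(\sigma)}.$$

\begin{lemma}\label{lem:densitybound}
There is a number $B=\e^{I_kd}\,d^{O(1)}$ such that $w_\sigma\le B$ for any clique $\sigma$ with $|\sigma|\le k$.
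\end{lemma}

\begin{proof}
If $\rho$ is a clique with $k$ points, then $m=1$ and $\det R=1-s_\rho\ge\e^{-2I_k}$ by Lemma \ref{lem:centre}(2). So $V(\rho)\ge1/B$ for a suitable $B$, by Lemma \ref{lem:laplace}(1). Now, for a uniform element of $\Omega_\sigma$, the law of $y_1$ given $y_2,\ldots,y_m$ is uniform on the set of the common neighbours of a clique with $k$ points. Thus $\pi_\sigma$ is a mixture of measures with densities at most $B$.
\end{proof}

Suppose that $n\ge\e^{\beta d}$ with $\beta>I_k$. Then $d=O(\log n)$, and $n/B\ge n^{\delta}$ for some fixed $\delta>0$ when $d$ is large.

\begin{lemma}\label{lem:counting}
With high probability, uniformly over all the faces $\sigma$ of $X^k(n,d,\tau,\tau')$,
$$W(\sigma)=(1+o(1))\,n^{k+1-|\sigma|}\,V(\sigma),$$
where $W(\sigma)$ counts the ordered completions of $\sigma$ to a face with $k+1$ vertices. In particular, the complex is pure of dimension $k$.
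\end{lemma}

\begin{proof}
Fix a set $\sigma$ of $j\le k$ indices. Condition on the corresponding points, and suppose that they form a clique. The variables $w_\sigma(x_i)$, $i\notin\sigma$, are independent, with mean $1$ and with values in $[0,B]$. By Chernoff's inequality, their average differs from $1$ by more than $\frac1d$ with probability at most $2\exp(-\frac{n-j}{3Bd^2})$. There are $O(n^k)$ sets $\sigma$, so with high probability
$$\sum_{i\notin\sigma}V(\sigma x_i)=(1+o(1))\,n\,V(\sigma)$$
for all the faces with at most $k$ vertices. On the other hand, $W(\sigma)=\sum_{i\notin\sigma}W(\sigma\cup\{i\})$ for these faces, and $W=V=1$ on the faces with $k+1$ vertices. The result follows by descending induction on $|\sigma|$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The purity is given by Lemma \ref{lem:counting}. For a clique $\sigma$ with $j\le k-1$ points, we consider the kernel
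$$h_\sigma(y,z)=\frac{V(\sigma yz)}{\sqrt{V(\sigma y)\,V(\sigma z)}}=\sqrt{w_{\sigma y}(z)\,w_{\sigma z}(y)},$$
extended by $0$ when $\sigma yz$ is not a clique with $j+2$ points. By Lemma \ref{lem:densitybound}, $0\le h_\sigma\le B$ and $\int h_\sigma(y,z)^2\,\nu(dz)\le B$. The isometry $f\mapsto\sqrt{w_\sigma}\,f$ from $L^2(\pi_\sigma)$ to $L^2(\nu)$ intertwines $T_\sigma$ with the operator of kernel $h_\sigma$, and the latter vanishes on the orthogonal complement of the range. So the two operators have the same non-zero eigenvalues.

Fix $\eta_0>0$ small with respect to $\eta$ and to $\frac{\tau}{1+k\tau}$. By Theorem \ref{thm:continuous}, for $d$ large, all the eigenvalues of $T_\sigma$ with modulus larger than $\eta_0$ are positive, and the two largest ones are $1$ and $\gamma_\sigma+o(1)$.

Given a set $\sigma$ of $j$ indices, we condition on the corresponding points. If they form a clique, we apply Proposition \ref{prop:sampling} to the $n-j$ other points, with the parameter $\eta_0$. Since $n/B\ge n^\delta$, we can take a union bound over $\sigma$. By Weyl's inequality, with high probability, for every face $\sigma$ with $j\le k-1$ vertices, the matrix
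$$H_\sigma=\frac1{n-j}\big(1_{i\ne i'}\,h_\sigma(x_i,x_{i'})\big)_{i,i'\notin\sigma}$$
has its second eigenvalue within $14\eta_0$ of $\gamma_\sigma$, and its smallest eigenvalue at least $-13\eta_0$.

It remains to compare $H_\sigma$ with the matrix $A_\sigma$ of \eqref{eq:link}, which we complete by zero rows and columns for the indices that are not in the link. By Lemma \ref{lem:counting},
$$|H_\sigma(i,i')-A_\sigma(i,i')|\le o(1)\,A_\sigma(i,i')$$
uniformly in $\sigma$, $i$ and $i'$. As $A_\sigma$ has non-negative entries and norm $1$, this implies $\|H_\sigma-A_\sigma\|=o(1)$. The completion only adds zero eigenvalues, so it does not modify the second eigenvalue, which is positive. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:ball} and \ref{cor:annulus}]
We have $\e^{I_\infty d}\le n<\e^{I_\infty(d+1)}$, so Theorem \ref{thm:main} applies for every $k$, with $\beta=I_\infty$. By \eqref{eq:density}, two independent uniform points are adjacent with probability at most $(1-\tau^2)^{d/2}d^{C}$. The degree of a vertex is therefore a binomial variable with mean at most
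$$C\,d^C\,(1+\tau)^{d/2}\le n^{\eps_0+o(1)},\qquad\eps_0=\frac{\log(1+\tau)}{\log\frac1{1-\tau}}<\eps.$$
By Chernoff's inequality, all the degrees are at most $n^\eps$ with high probability. Corollary \ref{cor:ball} now follows from Theorem \ref{thm:main} and \eqref{eq:gammabounds}. For Corollary \ref{cor:annulus}, Lemma \ref{lem:centre}(2) shows that $\gamma_\sigma\to\frac\tau{1+|\sigma|\tau}$ as $\tau'\to\tau$, uniformly in the clique $\sigma$ and in $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:threshold}]
Let $p_r$ be the probability that $r\ge2$ independent uniform points form a clique. Lemma \ref{lem:laplace}(1), with $\sigma=\emptyset$ and with $r-1$ instead of $k$, gives
$$p_r=\big((1-\tau)^{r-1}(1+(r-1)\tau)\big)^{d/2}\,d^{O(1)},\qquad\text{hence}\qquad\frac{p_{k+1}}{p_k}=\e^{-I_kd}\,d^{O(1)}.$$
Since $\beta>I_{k-1}$, Lemma \ref{lem:counting} applies with $k-1$ instead of $k$. So, with high probability, there are $(1+o(1))\,n^kp_k$ ordered faces with $k$ vertices. The expected number of ordered faces with $k+1$ vertices is at most
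$$n^{k+1}p_{k+1}=\e^{-(I_k-\beta)d}\,d^{O(1)}\,n^kp_k.$$
Each such face contains only $k+1$ faces with $k$ vertices, and Markov's inequality ends the proof.
\end{proof}

\end{document}
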